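\documentclass[11pt, a4paper, twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ko}{\mathcal{K}_o}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lin}{\mathrm{lin}\,}
\newcommand{\suk}{\mathrm{h}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\va}{{\boldsymbol a}}
\newcommand{\vb}{{\boldsymbol b}}
\newcommand{\vt}{{\boldsymbol t}}
\newcommand{\vx}{{\boldsymbol x}}
\newcommand{\vy}{{\boldsymbol y}}
\newcommand{\vnull}{{\boldsymbol 0}}
\newcommand{\LE}{\#}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem{thmx}{Theorem}
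\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Minkowski's second theorem for lattice bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minkowski's second theorem bounds the volume of a symmetric convex body in terms of the norms of $n$ linearly independent lattice vectors. If the vectors have to form a basis, the classical bound of Mahler and Weyl has the constant $2\,n!$ in place of $2^n$. We prove that $C^n$ suffices for every norm, and we obtain the corresponding inequality for the lattice point enumerator. As consequences, we find the optimal order $\Theta(n)^n$ in the covering version of the discrete John theorem, and we lower the constant in the discrete reverse Meyer inequality of Freyer and Henk from $O(n^2)$ to $O(n)$.
\end{abstract}

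\maketitle

\section{Introduction}
\label{sec:intro}

A basic task in the Geometry of Numbers is to control the size of a convex body by a few short lattice vectors. Let $\Ko^n$ be the family of origin-symmetric convex bodies in $\R^n$, and let $|\cdot|_K$ be the norm with unit ball $K\in\Ko^n$. If linearly independent points $\va_1,\dots,\va_n$ of a lattice $\Lambda\subseteq\R^n$ attain the successive minima $\lambda_i(K,\Lambda)$, then Minkowski's second theorem states that
\begin{equation}
\label{eq:minkowski}
|\va_1|_K\cdots|\va_n|_K\,\vol(K)\leq 2^n\det\Lambda .
\end{equation}
These points need not generate $\Lambda$, and so they cannot serve as lattice coordinates. The usual remedy is a lemma of Mahler and Weyl (see \cite[Ch.~V, Lemma 8]{cassels}), which provides a basis with $|\vb_i|_K\leq\max\{1,i/2\}\,\lambda_i(K,\Lambda)$. It turns \eqref{eq:minkowski} into
\begin{equation}
\label{eq:mahlerweyl}
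|\vb_1|_K\cdots|\vb_n|_K\,\vol(K)\leq 2\,n!\,\det\Lambda .
\end{equation}
The factorial is passed on to the applications. Freyer and Henk \cite{fh} remark that it costs a factor $n$ in their bound on the lattice point enumerator via slices. Solunov \cite{solunov} points to the same step as the place where his bound in the discrete John theorem might be improved. This suggests the following problem.

\begin{question}
Does \eqref{eq:mahlerweyl} hold with a constant that is only exponential in $n$?
\end{question}

A comparison with the successive minima cannot answer it. There are lattices in which every basis satisfies $\prod_i|\vb_i|_K\geq n^{(1-o(1))n}\prod_i\lambda_i(K,\Lambda)$ (cf.\ Example \ref{ex:code}). Nevertheless, the answer is affirmative.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that for every $K\in\Ko^n$, every $n$-dimensional lattice $\Lambda\subseteq\R^n$ has a basis $\vb_1,\dots,\vb_n$ with
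\begin{equation*}
|\vb_1|_K\cdots|\vb_n|_K\,\vol(K)\leq C^n\det\Lambda .
\end{equation*}
\end{theorem}

The cube $[-1,1]^n$ and the lattice $\Z^n$ show that $C\geq 2$, so the theorem is optimal up to the value of $C$. We do not determine this value.

Betke, Henk and Wills \cite{bhw} proposed a version of \eqref{eq:minkowski} for the lattice point enumerator $\LE_\Lambda(K)=|K\cap\Lambda|$. Their conjectured bound $\prod_i\lfloor 2/\lambda_i(K,\Lambda)+1\rfloor$ was proved up to an exponential factor by Henk \cite{henk}, and the factor was improved by Malikiosis \cite{malikiosis}. This discrete inequality also holds for bases, and one basis works for all dilates of $K$.

\begin{theorem}
\label{thm:enumerator}
The basis and the constant in Theorem \ref{thm:main} can be chosen such that for all $t>0$
\begin{equation*}
\LE_\Lambda(tK)\leq C^n\prod_{i=1}^n\max\Big\{1,\frac{t}{|\vb_i|_K}\Big\}.
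\end{equation*}
\end{theorem}

Our first application concerns the discrete John theorem of Tao and Vu \cite{taovu}, which approximates $K\cap\Z^n$ by a \emph{progression}
\begin{equation}
\label{eq:gap}
P=\Big\{\sum_{i=1}^n z_i\va_i : z_i\in\Z,\ |z_i|\leq h_i\Big\}.
\end{equation}
Here $\va_1,\dots,\va_n\in\Z^n$ are linearly independent and the $h_i$ are non-negative integers. We write $\LE=\LE_{\Z^n}$. Van Hintum and Keevash \cite{vhk} found a progression $P\supseteq K\cap\Z^n$ with $|P|\leq O(n)^{3n}\LE(K)$. In a recent preprint, Solunov \cite{solunov} improved the factor to $O(n)^{2n}$ and showed that it has to be at least $\Omega(n)^n$. For the approximation from inside, Berg and Henk \cite{berghenk} found a progression $P\subseteq K$ with $\LE(K)\leq O(n)^n|P|$, and they gave the lower bound $(2^n+1)/3$ for this factor. We close both gaps.

\begin{theorem}
\label{thm:john}
\hfill
\begin{enumerate}
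\item For every $K\in\Ko^n$ there is a progression $P\supseteq K\cap\Z^n$, generated by a basis of $\Z^n$, with $|P|\leq O(n)^n\,\LE(K)$.
\item For every $n$ there is a $K\in\Ko^n$ such that $\LE(K)\geq (n/6)^n|P|$ for all progressions $P\subseteq K$.
\end{enumerate}
Hence the optimal factor in both problems is $\Theta(n)^n$.
\end{theorem}

Next we turn to slices. M.~Meyer's inequality \cite{meyer} bounds the volume of a convex body from below by its coordinate sections. Freyer and Henk \cite[Theorem 1.2]{fh} proved a discrete reverse inequality, in which the coordinates are given by a lattice basis adapted to $K$. For affine slices their constant is $O(n^2)$.

\begin{theorem}
\label{thm:meyer}
For every $K\in\Ko^n$ there are a basis $\vb_1,\dots,\vb_n$ of $\Z^n$ and points $\vt_1,\dots,\vt_n\in\Z^n$ with
\begin{equation*}
\LE(K)^{\frac{n-1}{n}}\leq O(n)\Big(\prod_{i=1}^n\LE\big(K\cap(\vt_i+\vb_i^\perp)\big)\Big)^{\frac1n}.
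\end{equation*}
\end{theorem}

B\'ar\'any and Vershik \cite[Theorem 3]{bv} showed that, in suitable lattice coordinates, every convex body lies in a box of comparable volume. We obtain the right dependence on the dimension, without assuming symmetry.

\begin{corollary}
\label{cor:box}
For every convex body $K\subseteq\R^n$ there is a $U\in\mathrm{GL}(n,\Z)$ such that $UK$ lies in an axis-parallel box of volume at most $O(n)^n\vol(K)$. For the standard simplex the factor $n!$ is needed.
\end{corollary}

Let us sketch the proof of Theorem \ref{thm:main}. We split the lattice into blocks according to the volumes of slices and projections of $K$. In each block a moderate dilate of $K$ covers a large part of the torus. This forces the short lattice vectors to occupy many residue classes modulo every prime. A sieve then extends a partial basis by short vectors, until so few vectors are missing that a crude bound suffices for them.

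Several ingredients are borrowed. The covering estimate rests on a theorem of Regev and Stephens-Davidowitz \cite{rsd} and on the solution of Bourgain's slicing problem by Klartag and Lehec \cite{kl}. Filtrations by volume, and the transfer of Euclidean covering estimates to other norms by means of ellipsoids, appear in the work of Dadush \cite{dadush} and of Reis and Rothvoss \cite{rr} on covering radii. The count of residue classes uses Ruzsa's covering argument (see \cite[Section 2.4]{tvbook}), iterated in the spirit of Bukh's bound for sums of dilates \cite{bukh}.

Section \ref{sec:prelim} fixes the notation and states the results that we quote. The covering estimate is proved in Section \ref{sec:covering} and the sieve is carried out in Section \ref{sec:primitive}. Theorems \ref{thm:main} and \ref{thm:enumerator} follow in Section \ref{sec:bases}. Section \ref{sec:applications} contains the proofs of the other statements above, and Section \ref{sec:arithmetic} gives two arithmetic consequences.

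\section{Preliminaries}
\label{sec:prelim}

Convex bodies are compact and have interior points in the space under consideration. We write $B_n$ for the Euclidean unit ball and use that $\vol(B_n)\leq(5/\sqrt n)^n$. The polar body of $K\in\Ko^n$ is $K^\star$, so that $|\cdot|_{K^\star}$ is the support function $\suk_K$. The orthogonal projection of a set $X$ onto a subspace $E$ is $X|E$. Volumes are taken in the appropriate dimension, and in dimension $0$ volumes and determinants equal $1$. We put $\log^+x=\max\{0,\log x\}$.

Let $\Lambda\subseteq\R^n$ be an $n$-dimensional lattice. A \emph{lattice subspace} is a linear subspace $L$ spanned by points of $\Lambda$. In this case $\Lambda\cap L$ and $\Lambda|L^\perp$ are lattices, and the product of their determinants is $\det\Lambda$. Only finitely many lattice subspaces have $\det(\Lambda\cap L)$ below a given bound.

Given $K\in\Ko^n$ and lattice subspaces $L\subseteq L'$, we set
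\begin{equation*}
v(L'/L)=\frac{\vol\big((K\cap L')|L^\perp\big)}{\det\big((\Lambda\cap L')|L^\perp\big)},\qquad v(L)=v(L/\{\vnull\}).
\end{equation*}
For $L\subseteq L'\subseteq L''$ one has
\begin{equation}
\label{eq:rs}
v(L''/L)\leq v(L'/L)\,v(L''/L')\leq 2^{\dim L''-\dim L}\,v(L''/L).
\end{equation}
The left inequality follows from Fubini's theorem and Brunn's principle, by which the central slice of a symmetric convex body is the largest among its parallel slices. The right one follows from the inequality $\vol(K\cap E)\vol(K|E^\perp)\leq\binom{n}{\dim E}\vol(K)$ of Rogers and Shephard \cite{rs}. Moreover, any two lattice subspaces $L,M$ satisfy
\begin{equation}
\label{eq:diamond}
v\big(M/(M\cap L)\big)\leq v\big((M+L)/L\big),
\end{equation}
because the natural isomorphism between the two quotient spaces maps the first body into the second body and the first lattice into the second lattice.

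A \emph{primitive system} is a subset of a lattice basis. Suppose that $\vx_1,\dots,\vx_n\in\Lambda$ are linearly independent and that $\vx_1,\dots,\vx_k$ form a primitive system. Then this system can be completed to a basis by points of the parallelepiped
\begin{equation}
\label{eq:completion}
[\vnull,\vx_1]+\dots+[\vnull,\vx_n].
\end{equation}
Indeed, for $i>k$ one takes a lattice point $\sum_{j\leq i}\alpha_j\vx_j$ with all $\alpha_j\in[0,1]$ and with the least positive $\alpha_i$.

We will use the inequalities of van der Corput (see \cite[Ch.~III]{cassels}) and Kuperberg \cite{kuperberg}: for $K\in\Ko^n$,
\begin{equation}
\label{eq:classical}
\vol(K)\leq 2^n\LE(K)\qquad\text{and}\qquad\vol(K)\vol(K^\star)\geq\frac{\pi^n}{n!}.
\end{equation}
Two deeper results are needed. The first is a special case of Pisier's theorem on regular $M$-ellipsoids.

\begin{thmx}[\cite{pisier}]
\label{thm:pisier}
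There is an absolute constant $c_1\geq1$ with the following property. Every $K\in\Ko^n$ admits an origin-symmetric ellipsoid $\mathcal E$ such that for all $u\geq1$, the body $K$ is covered by at most $\eu^{c_1n/u}$ translates of $u\mathcal E$, and $\mathcal E$ is covered by at most $\eu^{c_1n/u}$ translates of $uK$.
\end{thmx}

A lattice is \emph{stable} if its determinant is $1$ and all its sublattices have determinant at least $1$. Regev and Stephens-Davidowitz \cite[Section 6]{rsd} bounded the covering radius of a stable lattice by $O(\sqrt n)$ times the largest isotropic constant in dimensions up to $n$. By the theorem of Klartag and Lehec \cite{kl}, isotropic constants are bounded. Together these give the second result.

\begin{thmx}[\cite{rsd,kl}]
\label{thm:stable}
There is an absolute constant $c_0\geq1$ such that $\Lambda+c_0\sqrt n\,B_n=\R^n$ for every stable $n$-dimensional lattice $\Lambda\subseteq\R^n$.
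\end{thmx}

Every lattice $\Lambda$ has a \emph{canonical filtration} (see \cite{grayson} or \cite[Section 2]{rsd}). This is a chain of lattice subspaces $\{\vnull\}=F_0\subsetneq\dots\subsetneq F_l=\R^n$ such that each factor $(\Lambda\cap F_i)|F_{i-1}^\perp$ is a dilate of a stable lattice, and the dilation factors increase strictly with $i$. We list each dilation factor $\dim F_i-\dim F_{i-1}$ times, in decreasing order, and call the resulting numbers $\sigma_1\geq\dots\geq\sigma_n$ the \emph{scales} of $\Lambda$. Their product is $\det\Lambda$.

\section{Partial lattice coverings}
\label{sec:covering}

For a non-empty compact set $X\subseteq\lin\Lambda$, let $\theta(X,\Lambda)$ be the measure of the image of $X$ in the torus $(\lin\Lambda)/\Lambda$, where the torus has total measure $1$. We call
\begin{equation*}
\delta(X,\Lambda)=-\log\theta(X,\Lambda)
\end{equation*}
the \emph{covering defect} of $X$. It does not increase when $X$ is enlarged, or when $X$ and $\Lambda$ are projected along a lattice subspace. It is unchanged when a linear isomorphism is applied to both.

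\begin{lemma}
\label{lem:defect}
Let $\Lambda\subseteq\R^n$ be an $n$-dimensional lattice, and let $X,Y\subseteq\R^n$ be non-empty and compact.
\begin{enumerate}
\item If $X$ lies in a lattice subspace $L$, then
\begin{equation*}
\delta(X+Y,\Lambda)\leq\delta(X,\Lambda\cap L)+\delta(Y|L^\perp,\Lambda|L^\perp).
\end{equation*}
\item If $N$ translates of $Y$ cover $X$, then $\delta(Y,\Lambda)\leq\delta(X,\Lambda)+\log N$.
\item We have $\LE_\Lambda(X)\,\theta(Y,\Lambda)\leq\vol(X+Y)/\det\Lambda$.
\item If $K\in\Ko^n$ and $\delta(K,\Lambda)\leq1/2$, then $2K+\Lambda=\R^n$, and $4K\cap\Lambda$ generates $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The fibres of the map $\R^n/\Lambda\to L^\perp/(\Lambda|L^\perp)$ are the cosets of $L/(\Lambda\cap L)$. If a fibre meets the image of $Y$, then its intersection with the image of $X+Y$ contains a translate of the image of $X$. Now apply Fubini's theorem.

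(2) This is the subadditivity of the measure.

(3) A coset of $\Lambda$ that meets $Y$ has at least $\LE_\Lambda(X)$ points in $X+Y$. Integrate over the torus.

(4) The image of $K$ has measure greater than $1/2$, so it meets each of its translates. This means $2K+\Lambda=\R^n$. Let $\Lambda'$ be the group generated by $4K\cap\Lambda$. The closed sets $2K+\Lambda'$ and $2K+(\Lambda\setminus\Lambda')$ are disjoint and cover $\R^n$. By connectedness, the second one is empty.
\end{proof}

For Euclidean balls the covering defect is controlled by the scales.

\begin{lemma}
\label{lem:ball}
Let $\Lambda\subseteq\R^n$ have scales $\sigma_1,\dots,\sigma_n$, and let $\rho>0$. Then
\begin{equation*}
\delta(c_0\sqrt n\,\rho B_n,\Lambda)\leq\sum_{i=1}^n\log^+(\sigma_i/\rho).
\end{equation*}
\end{lemma}

\begin{proof}
Consider a factor of the canonical filtration, of dimension $m$ and scale $\sigma$. By Theorem \ref{thm:stable}, its Voronoi cell $V$ lies in the ball of radius $c_0\sqrt m\,\sigma$. Hence the $m$-dimensional ball of radius $c_0\sqrt m\,\rho$ contains $\min\{1,\rho/\sigma\}V$. Its covering defect with respect to the factor is therefore at most $m\log^+(\sigma/\rho)$. The balls belonging to the different factors lie in mutually orthogonal subspaces, so their sum is contained in $c_0\sqrt n\,\rho B_n$. Repeated use of Lemma \ref{lem:defect}~(1) finishes the proof.
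\end{proof}

We now pass to arbitrary bodies. Under a volume condition on the projections, the covering defect of a dilate decays like a power of the dilation factor.

\begin{proposition}
\label{prop:decay}
There is an absolute constant $c_2\geq1$ with the following property. Let $K\in\Ko^n$ satisfy $\vol(K|L^\perp)\geq\det(\Lambda|L^\perp)$ for all lattice subspaces $L$ of $\Lambda$. Then
\begin{equation*}
\delta(c_2s^3K,\Lambda)\leq n/s\qquad\text{for all }s\geq1.
\end{equation*}
\end{proposition}

\begin{proof}
After a linear transformation, the ellipsoid of Theorem \ref{thm:pisier} is $B_n$. Fix $i$, and let $r\geq i$ be the last index with $\sigma_r=\sigma_i$. Some member $L$ of the canonical filtration has codimension $r$ and satisfies $\det(\Lambda|L^\perp)=\sigma_1\cdots\sigma_r$. Since $K$ is covered by at most $\eu^{c_1r}$ balls of radius $n/r$, we get
\begin{equation*}
\sigma_i^r\leq\det(\Lambda|L^\perp)\leq\vol(K|L^\perp)\leq\eu^{c_1r}\Big(\frac nr\Big)^r\Big(\frac5{\sqrt r}\Big)^r.
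\end{equation*}
Thus $\sigma_i\leq a\,n\,i^{-3/2}$, where $a=5\eu^{c_1}$. For $u\geq1$, Lemma \ref{lem:ball} with $\rho=a\,u^{3/2}/\sqrt n$ gives
\begin{equation*}
\delta(c_0a\,u^{3/2}B_n,\Lambda)\leq\frac32\sum_{i=1}^n\log^+\frac{n}{ui}\leq\frac32\int_0^{n/u}\log\frac{n}{ux}\,\mathrm dx=\frac{3n}{2u}.
\end{equation*}
We cover $B_n$ by at most $\eu^{c_1n/u}$ translates of $uK$. By Lemma \ref{lem:defect}~(2),
\begin{equation*}
\delta(c_0a\,u^{5/2}K,\Lambda)\leq(c_1+2)\,n/u.
\end{equation*}
The choice $u=(c_1+2)s$ proves the claim.
\end{proof}

The same tools bound the lattice point enumerator by the volumes of slices. This consequence of Theorems \ref{thm:pisier} and \ref{thm:stable} is needed only for Theorem \ref{thm:enumerator}.

\begin{proposition}
\label{prop:slices}
For $K\in\Ko^n$ and an $n$-dimensional lattice $\Lambda$ there is a lattice subspace $L$, possibly $\{\vnull\}$, with $\LE_\Lambda(K)\leq O(1)^n\,v(L)$.
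\end{proposition}

\begin{proof}
Again we may assume that the ellipsoid of Theorem \ref{thm:pisier} is $B_n$. Put $\rho=1/(c_0\sqrt n)$. Then $\vol(K+B_n)\leq\eu^{c_1n}\vol(2B_n)\leq O(1)^n\rho^n$. Let $L$ be the member of the canonical filtration that comprises the scales $\sigma_i\leq\rho$, and let $d=\dim L$. Lemma \ref{lem:defect}~(3) and Lemma \ref{lem:ball} yield
\begin{equation*}
\LE_\Lambda(K)\leq\frac{\vol(K+B_n)}{\prod_{i=1}^n\min\{\sigma_i,\rho\}}\leq O(1)^n\frac{\rho^d}{\det(\Lambda\cap L)}.
\end{equation*}
The ball $B_n\cap L$ contains a cube of edge length $\rho$, and it is covered by at most $\eu^{c_1n}$ translates of $K$. By Brunn's principle, $\rho^d\leq\eu^{c_1n}\vol(K\cap L)$.
\end{proof}

\section{Short primitive systems}
\label{sec:primitive}

A vector extends a primitive system if and only if its image in the quotient lattice is not divisible by any prime. We therefore study short lattice vectors modulo a prime. It is essential that the bound in the next lemma does not depend on the prime.

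\begin{lemma}
\label{lem:residues}
Let $K\in\Ko^n$, let $\Lambda\subseteq\R^n$ be an $n$-dimensional lattice, let $p$ be a prime, and let $\varphi:\Lambda\to\F_p^h$ be a surjective homomorphism. Then
\begin{equation*}
|\varphi(10K\cap\Lambda)|\geq2^{h/2}\,\eu^{-\delta(K,\Lambda)}.
\end{equation*}
\end{lemma}

\begin{proof}
Write $N=|\varphi(10K\cap\Lambda)|$, $\theta=\theta(K,\Lambda)$ and $\Gamma=\ker\varphi$. Let $V(t)=p^h\theta(tK,\Gamma)$. This is the volume of the image of $tK$ in $\R^n/\Gamma$, divided by $\det\Lambda$. We claim that
\begin{equation}
\label{eq:three}
V(1)\geq\theta,\qquad V(5)\leq N,\qquad V(p)\geq p^h\theta.
\end{equation}
The first inequality holds since $\Gamma\subseteq\Lambda$. Two points of $5K$ in the same coset of $\Lambda$ differ by an element of $10K\cap\Lambda$. So the points of $5K$ in one coset of $\Lambda$ belong to at most $N$ cosets of $\Gamma$, which gives the second inequality. For the third, note that $p\Lambda\subseteq\Gamma$, and hence $\theta(pK,\Gamma)\geq\theta(pK,p\Lambda)=\theta$.

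Choose a maximal set $T\subseteq4K$ for which the sets $\vx+K+\Gamma$, $\vx\in T$, are pairwise disjoint. Then $|T|\leq V(5)/V(1)\leq N/\theta$, and maximality gives $4K\subseteq T+2K+\Gamma$. For $i\geq1$ we multiply this inclusion by the integer $2^{i-1}$ and obtain
\begin{equation*}
2^{i+1}K\subseteq2^{i-1}T+2^iK+\Gamma.
\end{equation*}
Therefore $V(2^{i+1})\leq(N/\theta)V(2^i)$. With $l=\lceil\log_2p\rceil$, it follows from \eqref{eq:three} that
\begin{equation*}
p^h\theta\leq V(2^l)\leq(N/\theta)^{l-1}V(2)\leq(N/\theta)^{l-1}N.
\end{equation*}
As $l\leq2\log_2p$, we conclude that $N/\theta\geq p^{h/l}\geq2^{h/2}$.
\end{proof}

The following proposition is the main step. It produces the basis vectors for one block. Its bound depends on a weight $w$, which may be much smaller than the ambient dimension $n$.

\begin{proposition}
\label{prop:block}
Let $K\in\Ko^n$, let $\Lambda\subseteq\R^n$ be an $n$-dimensional lattice, and let $L$ be a lattice subspace of codimension $m\geq1$. Denote the projection onto $L^\perp$ by a bar. Suppose that for some real numbers $w\geq m$ and $\gamma\geq1$ the following hold:
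\begin{enumerate}
\item[(a)] $\delta(s^3K,\Lambda)\leq w/s$ and $\delta(s^3K\cap L,\Lambda\cap L)\leq w/s$ for all $s\geq1$,
\item[(b)] $\vol(\overline K)\leq\gamma^w\det\overline\Lambda$.
\end{enumerate}
Then there are $\vb_1,\dots,\vb_m\in\Lambda$ whose projections form a basis of $\overline\Lambda$ and which satisfy
\begin{equation*}
\prod_{i=1}^m\max\{1,|\vb_i|_K\}\leq C_\gamma^{\,w},
\end{equation*}
where $C_\gamma$ depends only on $\gamma$.
\end{proposition}

\begin{proof}
We begin with some consequences of the assumptions. By (a) we have $\delta(\overline K,\overline\Lambda)\leq w$. So Lemma \ref{lem:defect}~(3) and (b) give
\begin{equation}
\label{eq:count}
\LE_{\overline\Lambda}(t\overline K)\leq\eu^w(t+1)^m\gamma^w\leq(6\gamma t)^w\qquad\text{for }t\geq1.
\end{equation}
Lemma \ref{lem:defect}~(4) and (a) with $s=2w$ show that
\begin{equation}
\label{eq:crude}
32w^3K\cap\Lambda\text{ generates }\Lambda,\qquad 16w^3(K\cap L)+(\Lambda\cap L)=L.
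\end{equation}
We set
\begin{equation*}
D=10^{11}\gamma,\qquad R=Dw^5,\qquad g_0=\sqrt{40\,w\log_2(\gamma wR)},
\end{equation*}
and note that $g_0>20$.

\smallskip
\noindent\emph{Claim.} Let $\vb_1,\dots,\vb_k\in RK\cap\Lambda$, $k\geq0$, project to a primitive system of $\overline\Lambda$, and suppose that $g=m-k\geq g_0$. Then there is a $\vb_{k+1}\in\Lambda$ with $|\vb_{k+1}|_K\leq D(w/g)^5$ such that $\overline\vb_1,\dots,\overline\vb_{k+1}$ is a primitive system.
\smallskip

To prove the claim, identify $\overline\Lambda/(\Z\overline\vb_1+\dots+\Z\overline\vb_k)$ with $\Z^g$, and let $\psi:\Lambda\to\Z^g$ be the natural surjection. Put $s=100w/g\geq100$ and
\begin{equation*}
A_j=\psi(10js^3K\cap\Lambda),\qquad j=0,1,2,\dots
\end{equation*}
Then $A_0=\{\vnull\}$ and $A_j+A_1\subseteq A_{j+1}$.

First we find a step at which these sets grow slowly. For $J=\lceil\gamma s^2\rceil$, the bound \eqref{eq:count} gives
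\begin{equation*}
|A_J|\leq(120\gamma^2s^5)^w\leq(\gamma s)^{10w}\leq2^{10\gamma sw}\leq2^{gJ/10}.
\end{equation*}
Hence there is an index $0\leq j<\gamma s^2$ with
\begin{equation}
\label{eq:slow}
|A_{j+1}|\leq2^{g/10}|A_j|.
\end{equation}
Every element of $A_j$ is the image of a lattice vector of norm at most $10\gamma s^5=D(w/g)^5\leq R$. It thus suffices to find an element of $A_j$ that is not divisible by any prime.

Let $p$ be a prime, and let $\chi:\Z^g\to\F_p^h$ be a surjective homomorphism with $h\geq g/2$. By (a) we have $\delta(s^3K,\Lambda)\leq g/100$. Lemma \ref{lem:residues}, applied to $s^3K$ and $\chi\circ\psi$, yields
\begin{equation*}
|\chi(A_1)|\geq2^{g/4}\eu^{-g/100}\geq2^{g/5}.
\end{equation*}
The translates of $A_j\cap\ker\chi$ by elements of $A_1$ with different images under $\chi$ are disjoint subsets of $A_{j+1}$. In view of \eqref{eq:slow}, this implies
\begin{equation}
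\label{eq:sieve}
|A_j\cap\ker\chi|\leq2^{-g/10}|A_j|.
\end{equation}

We apply \eqref{eq:sieve} separately to each prime up to $q=2^{g/10-1}$. All larger primes are treated together. Let $E\subseteq\R^g$ be the linear hull of those elements of $A_j$ that are divisible by a prime greater than $q$, and let $d=\dim E$. Choose $\vx_1,\dots,\vx_d\in RK\cap\Lambda$ whose images are linearly independent elements of this kind. By \eqref{eq:crude} we can add $\vx_{d+1},\dots,\vx_g\in RK\cap\Lambda$ such that
\begin{equation*}
I=\big|\det\big(\psi(\vx_1),\dots,\psi(\vx_g)\big)\big|\neq0.
\end{equation*}
The divisibility of the first $d$ columns gives $I\geq q^d\geq2^{gd/20}$. On the other hand, $I$ is the index in $\overline\Lambda$ of the lattice generated by $\overline\vb_1,\dots,\overline\vb_k,\overline\vx_1,\dots,\overline\vx_g$. These vectors and their negatives span a cross-polytope of volume $2^mI\det\overline\Lambda/m!$ inside $R\overline K$. So (b) gives
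\begin{equation*}
I\leq m!\,R^m\gamma^w\leq(\gamma wR)^w=2^{g_0^2/40}.
\end{equation*}
It follows that $d\leq g_0^2/(2g)\leq g/2$.

The group $\Z^g/(\Z^g\cap E)$ is free of rank $g-d\geq g/2$. Reducing it modulo $2$ and applying \eqref{eq:sieve}, we see that $E$ contains at most $2^{-g/10}|A_j|$ elements of $A_j$. By \eqref{eq:sieve}, the same holds for $p\Z^g$, for each of the at most $q-1$ primes $p\leq q$. Altogether, at most $q\,2^{-g/10}|A_j|=|A_j|/2$ elements of $A_j$ are divisible by a prime. This proves the claim.

Starting from $k=0$, we apply the claim as long as $m-k\geq g_0$. This leaves us with vectors $\vb_1,\dots,\vb_k\in RK\cap\Lambda$, where $m-k<g_0$ and
\begin{equation}
\label{eq:good}
\prod_{i=1}^k\max\{1,|\vb_i|_K\}\leq\prod_{g=1}^mD\Big(\frac wg\Big)^5=D^m\Big(\frac{w^m}{m!}\Big)^5\leq(D\eu^5)^w.
\end{equation}
By \eqref{eq:crude}, their projections can be extended to $m$ linearly independent points of $R\overline K\cap\overline\Lambda$. Hence, by \eqref{eq:completion}, they can be completed to a basis of $\overline\Lambda$ by points of $mR\overline K$. Each of these points is the projection of some $\vy\in mRK$ and of some $\vb\in\Lambda$. As $\vb-\vy\in L$, the second part of \eqref{eq:crude} allows us to change $\vb$ by an element of $\Lambda\cap L$ so that $|\vb-\vy|_K\leq16w^3$. Then $|\vb|_K\leq2wR$.

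The last $m-k$ vectors therefore contribute at most $(2wR)^{g_0}$ to the product. The logarithm of this number is $O(\sqrt w\,\log^{3/2}(2w))=O(w)$, with constants depending only on $\gamma$. Together with \eqref{eq:good}, this proves the proposition.
\end{proof}

\section{Minkowski-type inequalities for bases}
\label{sec:bases}

We first show that the successive minima are too small to be a benchmark for a basis.

\begin{example}
\label{ex:code}
Fix $\varepsilon\in(0,1)$. By the Gilbert--Varshamov bound there is an $\alpha>0$ such that for all large $n$ some binary linear code $\mathcal C\subseteq\{0,1\}^n$ has dimension at least $(1-\varepsilon)n$ and minimum distance at least $\alpha n$. Let $\Lambda=\Z^n+\frac12\mathcal C$, and let $K$ be the unit ball of the $\ell_1$-norm. All points of $\Lambda\setminus\Z^n$ have norm at least $\alpha n/2$, so for large $n$ all successive minima equal $1$. A basis of $\Lambda$ has to generate $\Lambda/\Z^n\cong\mathcal C$. Hence it has at least $(1-\varepsilon)n$ members outside $\Z^n$, and
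\begin{equation*}
\prod_{i=1}^n|\vb_i|_K\geq(\alpha n/2)^{(1-\varepsilon)n}\prod_{i=1}^n\lambda_i(K,\Lambda).
\end{equation*}
\end{example}

In their place we use numbers $\tau_1,\dots,\tau_n$ that are defined by volumes of slices and projections.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:enumerator}]
We construct an increasing chain of lattice subspaces $L_j$, $j\in\Z$, such that $L_j$ maximizes
\begin{equation}
\label{eq:rule}
2^{j\dim L}\,v(L/L_{j-1})
\end{equation}
among all lattice subspaces $L\supseteq L_{j-1}$. A maximizer exists, because the slices of a fixed body have bounded volume and only finitely many lattice subspaces have determinant below a given bound. For the same reason $v(L)$ is bounded. So we can start with $L_j=\{\vnull\}$ for all sufficiently negative $j$ and then proceed recursively. The chain becomes stationary. Its final member is $\R^n$, since otherwise $L=\R^n$ would give a larger value in \eqref{eq:rule} for large $j$.

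Put $n_j=\dim L_j-\dim L_{j-1}$, and let $\tau_1\leq\dots\leq\tau_n$ be the list in which $2^j$ occurs $n_j$ times. We first bound the slices of $K$ in terms of these numbers.

Let $L$ be a lattice subspace with $L_{j-1}\subseteq L\subseteq L_j$, and let $k=\dim L-\dim L_{j-1}$. The left inequality of \eqref{eq:rs} and the choice of $L_j$ give
\begin{equation}
\label{eq:lower}
v(L_j/L)\geq\frac{v(L_j/L_{j-1})}{v(L/L_{j-1})}\geq2^{-j(n_j-k)}.
\end{equation}
The right inequality of \eqref{eq:rs} and the choice of $L_{j-1}$ give
\begin{equation}
\label{eq:upper}
v(L/L_{j-1})\leq2^{n_{j-1}+k}\frac{v(L/L_{j-2})}{v(L_{j-1}/L_{j-2})}\leq2^{n_{j-1}+2k}\,2^{-jk}.
\end{equation}
Now let $M$ be an arbitrary lattice subspace. Put $M_j=M\cap L_j$ and $k_j=\dim M_j-\dim M_{j-1}$, so that $k_j\leq n_j$. By \eqref{eq:rs}, \eqref{eq:diamond} and \eqref{eq:upper},
\begin{equation}
\label{eq:allslices}
v(M)\leq\prod_jv(M_j/M_{j-1})\leq\prod_jv\big((M_j+L_{j-1})/L_{j-1}\big)\leq8^n\prod_j2^{-jk_j}.
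\end{equation}

Next we construct the basis. Define the weights
\begin{equation*}
w_j=\sum_{i\leq j}2^{-(j-i)/6}\,n_i.
\end{equation*}
They satisfy $w_j\geq n_j$ and $2w_j\geq n_{j-1}+2n_j$, and
\begin{equation}
\label{eq:weights}
\sum_jw_j=\frac n{1-2^{-1/6}}\leq10n.
\end{equation}
Fix $j$ with $n_j>0$. We check the assumptions of Proposition \ref{prop:block} in the space $L_j$, for the body $K'=4c_22^j(K\cap L_j)$, the lattice $\Lambda\cap L_j$, the subspace $L_{j-1}$ and the weight $w_j$.

Let $s\geq1$. For $i\leq j$ with $n_i>0$, put $s_i=2^{(j-i)/6}s$ and
\begin{equation*}
Y_i=c_2s_i^3\,2^i(K\cap L_i)=2^{-(j-i)/2}\,c_2s^3\,2^j(K\cap L_i).
\end{equation*}
By \eqref{eq:lower}, Proposition \ref{prop:decay} applies to the body $2^i(K\cap L_i)|L_{i-1}^\perp$ and the lattice $(\Lambda\cap L_i)|L_{i-1}^\perp$. Hence
\begin{equation*}
\delta\big(Y_i|L_{i-1}^\perp,(\Lambda\cap L_i)|L_{i-1}^\perp\big)\leq n_i/s_i.
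\end{equation*}
Since $\sum_{l\geq0}2^{-l/2}<4$, the Minkowski sum of the $Y_i$ lies in $s^3K'$. Repeated use of Lemma \ref{lem:defect}~(1) gives
\begin{equation*}
\delta(s^3K',\Lambda\cap L_j)\leq\sum_{i\leq j}n_i/s_i=w_j/s.
\end{equation*}
Omitting $Y_j$ gives the same bound for $\delta(s^3K'\cap L_{j-1},\Lambda\cap L_{j-1})$. So (a) holds. By \eqref{eq:upper} with $L=L_j$, the ratio of volume to determinant in (b) is
\begin{equation*}
(4c_22^j)^{n_j}v(L_j/L_{j-1})\leq(4c_2)^{n_j}2^{n_{j-1}+2n_j}\leq(16c_2)^{w_j}.
\end{equation*}
So (b) holds with the absolute constant $\gamma=16c_2$.

Proposition \ref{prop:block} provides $n_j$ vectors of $\Lambda\cap L_j$ that form a basis modulo $\Lambda\cap L_{j-1}$. The product of $\max\{1,|\vb|_K/2^j\}$ over these vectors is at most $(4c_2C_\gamma)^{w_j}$. Taken together, in the order of increasing $j$, they form a basis $\vb_1,\dots,\vb_n$ of $\Lambda$. By \eqref{eq:weights},
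\begin{equation}
\label{eq:basis}
\prod_{i=1}^n\max\Big\{1,\frac{|\vb_i|_K}{\tau_i}\Big\}\leq(4c_2C_\gamma)^{10n}.
\end{equation}

For $M=\R^n$, inequality \eqref{eq:allslices} reads $\tau_1\cdots\tau_n\vol(K)\leq8^n\det\Lambda$. Combined with \eqref{eq:basis}, this proves Theorem \ref{thm:main}.

Finally, let $t>0$. We apply Proposition \ref{prop:slices} to $tK$ and then use \eqref{eq:allslices}. For a suitable lattice subspace $M$ this gives
\begin{equation*}
\LE_\Lambda(tK)\leq O(1)^n\,t^{\dim M}v(M)\leq O(1)^n\prod_j\Big(\frac t{2^j}\Big)^{k_j}\leq O(1)^n\prod_{i=1}^n\max\Big\{1,\frac t{\tau_i}\Big\}.
\end{equation*}
As $\max\{1,t/\tau_i\}\leq\max\{1,|\vb_i|_K/\tau_i\}\max\{1,t/|\vb_i|_K\}$, Theorem \ref{thm:enumerator} follows from \eqref{eq:basis}.
\end{proof}

\section{Progressions, slices and boxes}
\label{sec:applications}

The upper bounds in this section come from Theorem \ref{thm:main}, applied to a polar body. From now on, $C$ denotes the constant of that theorem.

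\begin{proof}[Proof of Theorem \ref{thm:john}]
(1) We show that there is a progression $P\supseteq K\cap\Z^n$, generated by a basis, with
\begin{equation}
\label{eq:outer}
|P|=\prod_{i=1}^n(2h_i+1)\leq(2C)^n\,n!\,\LE(K).
\end{equation}
Suppose first that $K\cap\Z^n$ spans $\R^n$. Let $\vb_1,\dots,\vb_n$ be the basis of $\Z^n$ that Theorem \ref{thm:main} provides for $K^\star$, and let $\va_1,\dots,\va_n$ be the dual basis. The $i$th coordinate of a point $\vx\in K\cap\Z^n$ with respect to the dual basis is the integer $\langle\vx,\vb_i\rangle$. So the progression \eqref{eq:gap} with $h_i=\lfloor\suk_K(\vb_i)\rfloor$ contains $K\cap\Z^n$. For each $i$ this coordinate is non-zero for some $\vx\in K\cap\Z^n$, whence $\suk_K(\vb_i)\geq1$. With \eqref{eq:classical} we obtain
\begin{equation*}
|P|\leq3^n\prod_{i=1}^n|\vb_i|_{K^\star}\leq\frac{(3C)^n}{\vol(K^\star)}\leq C^nn!\,\vol(K)\leq(2C)^nn!\,\LE(K).
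\end{equation*}
If $K\cap\Z^n$ spans a subspace $L$ of dimension $d<n$, we apply this argument to $K\cap L$ and $\Z^n\cap L$. We then extend $\va_1,\dots,\va_d$ to a basis of $\Z^n$ and set $h_i=0$ for $i>d$.

(2) By linear invariance we may replace $\Z^n$ by any lattice. The $\ell_1$-ball of radius $n/(2\eu)$ has volume $(n/\eu)^n/n!<1$. By the Minkowski--Hlawka theorem (see \cite[Ch.~VI]{cassels}), there is a lattice $\Lambda$ of determinant $1$ whose non-zero points all have $\ell_1$-norm at least $n/(2\eu)$.

Let $K=[-r,r]^n$, and let $P\subseteq K$ be a progression \eqref{eq:gap} in $\Lambda$. Choosing $z_i=\pm h_i$ with suitable signs shows that $\sum_ih_i|a_{ij}|\leq r$ for every coordinate $j$. Summing over $j$, we find $\sum_ih_i\leq2\eu r$. By the inequality of arithmetic and geometric means,
\begin{equation*}
|P|=\prod_{i=1}^n(2h_i+1)\leq\Big(1+\frac{4\eu r}n\Big)^n.
\end{equation*}
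Since $\LE_\Lambda(K)/(2r)^n\to1$ as $r\to\infty$, and since $2\eu<6$, every sufficiently large $r$ gives the desired body.

The bounds that match (1) and (2) are those of \cite{solunov} and \cite{berghenk} quoted in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meyer}]
Take the progression from \eqref{eq:outer}, and let $\vb_1,\dots,\vb_n$ be the basis of $\Z^n$ dual to its generators. The set $K\cap\Z^n$ is covered by $2h_i+1$ lattice hyperplanes parallel to $\vb_i^\perp$. One of them, say $\vt_i+\vb_i^\perp$, contains at least $\LE(K)/(2h_i+1)$ of its points. Multiplying these bounds, we get
\begin{equation*}
\prod_{i=1}^n\LE\big(K\cap(\vt_i+\vb_i^\perp)\big)\geq\frac{\LE(K)^n}{|P|}\geq\frac{\LE(K)^{n-1}}{(2Cn)^n}.\qedhere
\end{equation*}
\end{proof}

\begin{remark}
The same basis works in every codimension $k$. For a set $I$ of $k$ indices, some lattice translate of $\bigcap_{i\in I}\vb_i^\perp$ contains at least $\LE(K)/\prod_{i\in I}(2h_i+1)$ points of $K\cap\Z^n$. By \eqref{eq:outer}, the geometric mean of these $\binom nk$ numbers is at least $(2Cn)^{-k}\LE(K)^{(n-k)/n}$.
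\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:box}]
Apply Theorem \ref{thm:main} to $(K-K)^\star$ and $\Z^n$, and let $U$ be the matrix with rows $\vb_1,\dots,\vb_n$. The smallest axis-parallel box containing $UK$ has edge lengths $\suk_{K-K}(\vb_i)$. By \eqref{eq:classical} and the Rogers--Shephard bound $\vol(K-K)\leq4^n\vol(K)$ (see \cite{rs}), its volume is at most $(4C/\pi)^nn!\,\vol(K)$. The standard simplex has volume $1/n!$, and for every $U\in\mathrm{GL}(n,\Z)$ the edge lengths of its box are positive integers.
\end{proof}

\section{Linear equations and units}
\label{sec:arithmetic}

We conclude with two places in number theory where \eqref{eq:mahlerweyl} is used to pass from independent elements to generators. Siegel's lemma, in the form of Bombieri and Vaaler \cite{bombierivaaler}, yields short independent solutions of a linear system. For a basis of the solution lattice, \eqref{eq:mahlerweyl} introduces a factorial. Similarly, the bound of Bugeaud and Gy\H{o}ry \cite{bg} for a system of $r$ fundamental units contains $(r!)^2$. In both cases Theorem \ref{thm:main} removes one factorial.

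\begin{corollary}
\hfill
\begin{enumerate}
\item Let $A\in\Z^{m\times n}$ have rank $m<n$, and let $\Delta$ be the greatest common divisor of its $m\times m$ minors. Then $\Z^n\cap\ker A$ has a basis $\vx_1,\dots,\vx_{n-m}$ with
\begin{equation*}
\prod_{i=1}^{n-m}\|\vx_i\|_\infty\leq(C/2)^{n-m}\,\frac{\sqrt{\det(AA^T)}}{\Delta}.
\end{equation*}
\item Let $F$ be a number field with unit rank $r\geq1$ and regulator $R_F$, and let $h$ be the absolute logarithmic Weil height. Then $F$ has fundamental units $\varepsilon_1,\dots,\varepsilon_r$ with
\begin{equation*}
\prod_{i=1}^r\big([F:\Q]\,h(\varepsilon_i)\big)\leq(C/2)^r\,r!\,R_F.
\end{equation*}
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The lattice $\Z^n\cap\ker A$ has determinant $\sqrt{\det(AA^T)}/\Delta$. By Vaaler's theorem \cite{vaaler}, the slice $[-1,1]^n\cap\ker A$ has volume at least $2^{n-m}$. Apply Theorem \ref{thm:main} to this slice.

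(2) The logarithmic embedding, weighted by the local degrees and with one archimedean place omitted, maps the units onto a lattice of determinant $R_F$ in $\R^r$. By the product formula, $[F:\Q]\,h(\varepsilon)$ is at most the $\ell_1$-norm of the image of $\varepsilon$. Apply Theorem \ref{thm:main} to the unit ball of this norm, whose volume is $2^r/r!$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bv} I.~B\'ar\'any and A.~M.~Vershik. On the number of convex lattice polytopes. \emph{Geom. Funct. Anal.}, 2:381--393, 1992.

\bibitem{berghenk} S.~L.~Berg and M.~Henk. On a discrete John-type theorem. arXiv:1904.05280, 2019.

\bibitem{bhw} U.~Betke, M.~Henk, and J.~M.~Wills. Successive-minima-type inequalities. \emph{Discrete Comput. Geom.}, 9:165--175, 1993.

\bibitem{bombierivaaler} E.~Bombieri and J.~Vaaler. On Siegel's lemma. \emph{Invent. Math.}, 73:11--32, 1983.

\bibitem{bg} Y.~Bugeaud and K.~Gy\H{o}ry. Bounds for the solutions of unit equations. \emph{Acta Arith.}, 74:67--80, 1996.

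\bibitem{bukh} B.~Bukh. Sums of dilates. \emph{Combin. Probab. Comput.}, 17:627--639, 2008.

\bibitem{cassels} J.~W.~S.~Cassels. \emph{An Introduction to the Geometry of Numbers}. Springer, 1971.

\bibitem{dadush} D.~Dadush. On approximating the covering radius and finding dense lattice subspaces. In \emph{Proc. 51st ACM Symposium on Theory of Computing}, 2019.

\bibitem{fh} A.~Freyer and M.~Henk. Bounds on the lattice point enumerator via slices and projections. arXiv:2004.14097, 2020.

\bibitem{grayson} D.~R.~Grayson. Reduction theory using semistability. \emph{Comment. Math. Helv.}, 59:600--634, 1984.

\bibitem{henk} M.~Henk. Successive minima and lattice points. \emph{Rend. Circ. Mat. Palermo (2) Suppl.}, 70:377--384, 2002.

\bibitem{vhk} P.~van Hintum and P.~Keevash. Sharp bounds for a discrete John's theorem. \emph{Combin. Probab. Comput.}, 33, 2024.

\bibitem{kl} B.~Klartag and J.~Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.}, 35, 2025.

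\bibitem{kuperberg} G.~Kuperberg. From the Mahler conjecture to Gauss linking integrals. \emph{Geom. Funct. Anal.}, 18:870--892, 2008.

\bibitem{malikiosis} R.~Malikiosis. An optimization problem related to Minkowski's successive minima. \emph{Discrete Comput. Geom.}, 43:784--797, 2010.

\bibitem{meyer} M.~Meyer. A volume inequality concerning sections of convex sets. \emph{Bull. London Math. Soc.}, 20:151--155, 1988.

\bibitem{pisier} G.~Pisier. A new approach to several results of V.~Milman. \emph{J. Reine Angew. Math.}, 393:115--131, 1989.

\bibitem{rsd} O.~Regev and N.~Stephens-Davidowitz. A reverse Minkowski theorem. \emph{Ann. of Math. (2)}, 199:1--49, 2024.

\bibitem{rr} V.~Reis and T.~Rothvoss. The subspace flatness conjecture and faster integer programming. In \emph{Proc. 64th IEEE Symposium on Foundations of Computer Science}, 2023. arXiv:2303.14605.

\bibitem{rs} C.~A.~Rogers and G.~C.~Shephard. Convex bodies associated with a given convex body. \emph{J. London Math. Soc.}, 33:270--281, 1958.

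\bibitem{solunov} D.~Solunov. Improved bounds for a discrete John-type theorem. arXiv:2607.08937, 2026.

\bibitem{tvbook} T.~Tao and V.~Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.

\bibitem{taovu} T.~Tao and V.~Vu. John-type theorems for generalized arithmetic progressions and iterated sumsets. \emph{Adv. Math.}, 219:428--449, 2008.

\bibitem{vaaler} J.~D.~Vaaler. A geometric inequality with applications to linear forms. \emph{Pacific J. Math.}, 83:543--553, 1979.

\end{thebibliography}

\end{document}
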